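# Sharp bounds for the Hodge numbers of elliptic Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic Calabi–Yau threefold has Picard number at most 491, and that its base has Picard number at most 194. Both bounds are sharp, and no section is required. For fibrations with a rational section, we classify the threefolds of Picard number greater than 480 up to birational equivalence, and prove $|\chi|\le 960$ in the smooth case.

## 1. Introduction

A *Calabi–Yau threefold* is a complex projective threefold $X$ with canonical singularities, $K_X\sim0$ and $H^1(\mathcal O_X)=0$. It is *elliptic* if it has a surjective morphism with connected fibres onto a normal projective surface $B$.

Grassi [Gra] and Grassi–Wen [GW] relate the birational invariants of an elliptic fibration to those of its base and its Jacobian. Gross [Gro] and Filipazzi–Hacon–Svaldi [FHS] proved that elliptic Calabi–Yau threefolds are bounded, without explicit bounds. Since 1997 the record has been a threefold with $h^{1,1}=491$ over a base with $\rho(B)=194$ [AM, CPR]. These values were expected to be maximal [MT, Ta]. The best previous results are as follows.

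- Birkar and Lee [BL] proved $\rho(B)\le568$. The survey [Lee] of November 2026 lists $\rho(B)\le194$ as open.
- Kim, Vafa and Xu [KVX] derived 491 and 194 from physical assumptions about six-dimensional supergravity.
- Taylor [Ta] obtained $h^{2,1}\le491$ by counting Weierstrass parameters.
- The Mordell–Weil rank, which is one summand of $h^{1,1}$, is at most 28 [GMPSW].

**Theorem A.** *Every elliptic Calabi–Yau threefold $X\to B$ satisfies $\rho(X)\le491$ and $\rho(B)\le194$. Both bounds are attained.*

**Theorem B.** *If the fibration has a rational section and $\rho(X)>480$, then $X$ is birational to*
$$y^2=x^3+P(s)x+Q(s)+t+t^{-1},\qquad \deg P\le4,\quad \deg Q=7.\tag{$*$}$$
*The $\mathbb Q$-factorial terminal Calabi–Yau models of $(*)$ have Picard number 491.*

**Theorem C.** *A smooth elliptic Calabi–Yau threefold has $h^{1,1},h^{2,1}\le491$. If it has a rational section, its Euler characteristic satisfies $|\chi(X)|\le960$.*

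The known threefolds with Hodge numbers $(491,11)$ and $(11,491)$ show that Theorem C is sharp. The bound on $h^{2,1}$ is Taylor's, and we include a proof for completeness.

**Method.** As in [BL], we rule the base over $\mathbb P^1$ and distribute the degree of $-K_{\mathbb P^1}$ among the fibres. Each fibre receives a budget, and the budgets add up to 2. The divisors in a fibre are governed by a convex function on a tree of discs. Our budgets measure the length of its minimum locus as well as its minimum value. A degeneration argument then reduces the count of divisors to a count of Farey fractions. The resulting local inequality is Proposition 7. The additivity of Hodge numbers over K3 fibres was observed for toric hypersurfaces in [CCS].

## 2. Reduction to a count of valuations

### 2.1. Crepant divisors

Let $\Gamma$ be a genus one curve over the function field $L$ of a surface, and let $\Omega\ne0$ be a rational 3-form on the corresponding threefold. A divisorial valuation is *crepant* if $\Omega$ has order 0 along it. Write $\Omega=\eta\wedge\omega$, where $\eta$ is a 2-form of $L$ and $\omega$ corresponds to $dx/y$ on the Jacobian
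$$E:\ y^2=x^3+fx+g,\qquad \Delta=4f^3+27g^2.$$
For a normalized divisorial valuation $v$ of $L$, put
$$a(v)=1+\operatorname{ord}_v\eta-\min\{v(f)/4,\ v(g)/6\}.$$
Let $o(v)$ be the order of the minimal discriminant. Let $w(v)$ be the number of Galois orbits of components of the Kodaira fibre of $E$ at $v$. When $0<a(v)\le1$, Kodaira's table reads:

| $a(v)$ | 1/6 | 1/4 | 1/3 | 1/2 | 2/3 | 3/4 | 5/6 | 1 |
|---|---|---|---|---|---|---|---|---|
| fibre | $II^*$ | $III^*$ | $IV^*$ | $I_n^*$ | $IV$ | $III$ | $II$ | $I_n$ |
| $w(v)\le$ | 9 | 8 | 7 | $n+5$ | 3 | 2 | 1 | $\max(1,n)$ |

In particular $w\le\max(1,o)$.

**Lemma 1.** *The form $\Omega$ is regular along all divisorial valuations above $v$ if and only if $a(v)>0$. In that case, crepant valuations above $v$ exist only if $a(v)\le1$. Their number is then at most $w(v)$, with equality if $\Gamma=E$.*

*Proof.* Take the minimal regular model of $\Gamma$ over $\mathcal O_v$, with special fibre $F$ of multiplicity $\mu$. Its type is $\mu$ times the type of $E$ [LLR], and $\mu>1$ occurs only for $I_n$. Kodaira's canonical bundle formula gives
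$$\operatorname{div}\Omega=(\lceil a(v)\rceil-1)F+(1-1/\mu)F.$$
This divisor is effective exactly when $a(v)>0$. If so, valuations centred at closed points have positive order, and the components of $F$ are crepant exactly when $a(v)\le1$ and $\mu=1$.

If $\mu=1$, a Galois element acts on the components as it does for $E$, composed with a translation. Inspection of the affine Dynkin diagrams shows that the translation never increases the number of fixed components. Burnside's formula gives the inequality. ∎

### 2.2. The maximal base

Apply this to $X\to B$ and a generator $\Omega$ of $H^0(K_X)$. Then $a>0$ everywhere, and $a\le1$ on the curves of $B$. So $f,g$ define sections of $-4K$ and $-6K$ on $B$, hence also on its minimal resolution.

Repeatedly blow up the points where their multiplicities are at least $(4,6)$. This stops, because the ideal $(f^3,g^2)^{1/12}$ is klt and so has only finitely many exceptional divisors with $a\le1$. We obtain a smooth surface $Z\to B$ whose curves are exactly the valuations with $a\le1$.

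Choose a common open subset $U$ of $B$ and $Z$ over which the fibration is smooth. The localization sequences for class groups give
$$\operatorname{rk}\operatorname{Cl}X=\operatorname{rk}\operatorname{Pic}\Gamma+\rho(Z)+\#\{\text{prime divisors in }X\setminus X_U\}-\#\{\text{curves in }Z\setminus U\}.$$
By Lemma 1,
$$\rho(X)\le R:=\rho(Z)+1+\operatorname{rk}E(L)+\sum_{C\subset Z}(w(C)-1).\tag{1}$$
Moreover $R=\rho(Y)$, where $Y$ is a $\mathbb Q$-factorial terminalization of the Weierstrass model over $Z$.

We have $q(Z)=p_g(Z)=0$, and $-12K_Z$ is effective. Hence $Z$ is rational or an Enriques surface. In the Enriques case $E$ is the twist of a constant curve by the K3 cover, and $R=11$. If $Z=\mathbb P^2$, restriction to the generic line of a general pencil gives an elliptic surface with $h^{1,1}=30$, so $R\le30$ by Shioda–Tate.

We may therefore assume that there is a ruling $t:Z\to\mathbb P^1$. Write $L=\mathbb C(t,s)$ and take $\eta=dt\wedge ds$. Then $f,g$ are binary forms in $s$ of degrees 8 and 12 over $\mathbb C(t)$. They define an elliptic K3 surface $S$, with geometric Picard number $\rho(S)\le20$.

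Let $V_p$ be the set of valuations over $p\in\mathbb P^1$ with $a\le1$. We call its elements *vertices*. Put
$$N_p=\sum_{v\in V_p}w(v)-1,\qquad N_p^\circ=\tfrac52(\#V_p-1).$$
Formula (1) and Shioda–Tate give
$$R\le1+\rho(S)+\sum_pN_p,\qquad \rho(Z)=2+\tfrac25\sum_pN_p^\circ.\tag{2}$$
The factor $5/2$ lets us estimate the two sums together.

### 2.3. Changing the elliptic pencil

Call a pair $(f,g)$ of binary forms *admissible* if $a>0$ everywhere and every $V_p$ is nonempty. Sections 3–6 use only admissibility. Call the fibre types $II^*,III^*,IV^*$ *exceptional*.

**Lemma 2.** *We can replace $(f,g)$ by an admissible pair, without changing $\rho(S)$ or decreasing any $N_p$, so that one of the following holds:*

- *Case A: $S$ has an exceptional fibre.*
- *Case B: $S$ has no exceptional fibre, and all its fibres have Euler number at most 12.*

*If a replacement is needed, then $\rho(S)>10$, and either the Weierstrass threefold is unchanged birationally or the new $S$ has a $III^*$ fibre.*

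*Proof.* A fibre of Euler number greater than 12 is unique, so it is defined over $\mathbb C(t)$. It forces $\rho(S)>10$.

If it is $I_n^*$, then $n\ge7$. The zero section, the two near simple components and the first six double components form a $II^*$ configuration. The seventh double component is a section of the resulting pencil.

If it is $I_n$, then $n\ge13$. The zero section and the components $\Theta_{-3},\dots,\Theta_3$ form a $III^*$ configuration.

Both pencils are defined over $\mathbb C(t)$. Pass to the Jacobian, which has the same geometric Picard number, and apply Lemma 1. ∎

We make this replacement when estimating $N_p$, but **not** when estimating $N_p^\circ$.

## 3. The tree of discs

Fix $p$, given by $t=0$, and drop it from the notation. Let $K=\mathbb C((t))$. Consider the tree of discs
$$D(c,r)=\{\operatorname{val}(s-c)\ge r\},\qquad c\in\overline K,\ r\in\mathbb R,$$
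with distance measured by $r$. Galois orbits of points $\xi$ with rational $r$ correspond to divisorial valuations $v$ over $p$. The Gauss valuation $\operatorname{val}_\xi$ restricts to $v/m$, where $m=v(t)$ is the *multiplicity*. Define
$$\varphi=1+r-\min\Big\{\frac{\operatorname{val}_\xi f}4,\frac{\operatorname{val}_\xi g}6\Big\},\qquad\psi=1+r-\frac{\operatorname{val}_\xi\Delta}{12},\qquad\nu=12(\varphi-\psi)\ge0.$$
Then $a(v)=m\varphi$, and $m\nu$ is the pole order of the $j$-invariant. For a vertex, $o(v)=12-12m\psi$.

**Slopes.** Rescaling at $\xi$ and reducing gives binary forms $(\bar f,\bar g)\ne(0,0)$ over $\mathbb C$. If $\bar f\neq0$ then $a\in\frac14\mathbb Z$, and if $\bar g\ne0$ then $a\in\frac16\mathbb Z$.

The directions at $\xi$ are the points $z\in\mathbb P^1(\mathbb C)$. We also use "direction" for the corresponding component of the complement of $\xi$. The outgoing slopes of $\varphi$ and $\psi$ are
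$$\sigma(z)=1-\min\{\operatorname{ord}_z\bar f/4,\ \operatorname{ord}_z\bar g/6\}\qquad\text{and}\qquad1-e(z)/12,$$
where $e(z)$ counts the zeros of $\Delta$ in that direction. Since
$$\sum_z(1-\sigma(z))\le2,\qquad\sum_ze(z)=24,\tag{3}$$
both functions are convex along segments.

If $\nu(\xi)=0$, the reduction is an elliptic surface. When $\sigma(z)>0$, its fibre at $z$ has Euler number $e(z)$ and root rank at least $e(z)-2$. If $\nu(\xi)>0$, then $(\bar f,\bar g)=(-3q^2,2q^3)$ for a quartic $q$, and all slopes of $\varphi$ lie in $\frac12\mathbb Z$.

**The core.** The function $\varphi$ is piecewise affine and has positive slope towards every end of the tree. It attains a minimum $\lambda\in(0,1]$. By (3), the minimum locus is a point or a segment. We call it the *core* and denote its length by $\ell$. Directions leading away from it are *outward*. By convexity, the direction from the core towards an exceptional fibre of Euler number $e$ has slope at most $1-e/12$.

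**Galois action.** The fixed points are the discs with a centre in $K$. After a change of coordinate over $\mathbb C(t)$, any two of them lie on the *axis* $\{D(0,r)\}$. On the axis $v$ is monomial, $m$ is the denominator of $r$, and we identify $v$ with $(v(t),v(s))=(m,mr)$. The points of multiplicity one are the fixed points with $r\in\mathbb Z$. We call them *integer points*.

At a point of the axis, the Galois group rotates the directions with order $m$ and fixes the two axis directions. Directions with orbit of size $m$ are *free*, so all directions are free when $m=1$. The base change $t=t'^m$ and a translation move a free direction onto the axis. This multiplies $\varphi$ and distances by $m$, and preserves $a$ and $w$ on the valuations in that direction.

Let $v$ lie off the axis, let $v_1$ be the nearest axis point, and let $\sigma>0$ be the slope from $v_1$ towards $v$. Then $m(v_1)$ divides $m(v)$, and their distance lies in $m(v)^{-1}\mathbb Z$. Hence
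$$a(v)\ge a(v_1)+\sigma.\tag{4}$$

**Some integer point is a vertex.** Take $v\in V$ and a smooth ruled model on which no other component of the fibre is a $(-1)$-curve. Put $G=f^3+cg^2$ for general $c\in\mathbb C$, and
$$D=\tfrac1{12}\operatorname{div}\big(G\,(dt\wedge ds)^{-12}\big)\sim_{\mathbb Q}-K.\tag{5}$$
The fibre components have coefficients $1-a$ in $D$. If the negative part $D_-$ over $p$ were nonzero, then $0\ge-K\cdot D_-=D\cdot D_-\ge-D_-^2>0$. So all the components are vertices, and one of them has multiplicity one.

## 4. Budgets

Let $G$ be any binary form of degree 24 over $\mathbb C(t)$. In a suitable coordinate, $G=c_0\prod(s-x_i)^{e_i}$ with distinct $x_i$. Suppose that $\pi_{ij}=\pi_{ji}\ge0$, for $i\ne j$, are Galois-invariant rational numbers with $\sum_j\pi_{ij}=e_i/12$. A power of
$$I=c_0^{1/12}\prod_{i<j}(x_i-x_j)^{\pi_{ij}}$$
lies in $\mathbb C(t)^*$. Let $\delta_p(G)$ be the order of $I\partial_t$ at $p$. Then $\sum_p\delta_p(G)=2$.

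The distance from $\xi=D(c,r)$ to the line joining two ends $x,y$ is $r+\operatorname{val}(x-y)-\operatorname{val}_\xi(s-x)-\operatorname{val}_\xi(s-y)$. Summing gives
$$\varphi_G(\xi):=1+r-\frac{\operatorname{val}_\xi G}{12}=1-\delta_p(G)+\sum_{i<j}\pi_{ij}\operatorname{dist}(\xi,[x_i,x_j]).\tag{6}$$

If all $e_i<12$, we can use the Brewer–Durbin weights from sampling theory [Du]:
$$\pi_{ij}=\frac{e_ie_j}{12C}\Big(\frac1{12-e_i}+\frac1{12-e_j}\Big),\qquad C=2+\sum_i\frac{e_i}{12-e_i}.$$
For a set $J$ of zeros of total multiplicity $e_J$, they satisfy
$$\sum_{i<j\in J}\pi_{ij}=\frac1{12C}\sum_{i\in J}\frac{e_i(e_J-e_i)}{12-e_i}.\tag{7}$$
This equals $1/C$ whenever $e_J=12$.

Take $G=f^3+cg^2$ with $c$ general. Its zeros of multiplicity $10,9,8$ are the exceptional fibres, and all other multiplicities are at most 6. Use the weights above, unless there are two $II^*$ fibres. In that case give this pair weight $2/3$, join each of them to each other zero $x_j$ with weight $e_j/24$, and put $C=12$. A set of total multiplicity 12 again has internal weight $1/C$. Put
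$$\delta_p=\delta_p(G),\qquad\gamma_p=\delta_p-(1-\lambda_p).$$

**Lemma 3.** *We have $\ell\le C\gamma$. If $\ell>0$ and $S$ does not have two $II^*$ fibres, then $C\le2+c_1+c_2\le158/15$. Here $c_i=26/5,\ 10/3,\ 5/2$ or $2$, according as the largest exceptional fibre beyond the $i$-th end of the core is $II^*$, $III^*$, $IV^*$ or absent.*

*Proof.* We have $\varphi_G\le\varphi$. For general $c$, equality holds on any finite set of prescribed segments, and we include the finitely many cores of positive length. Then twelve zeros of $G$ lie beyond each end of such a core. Evaluating (6) at one end gives the first claim. The numbers $c_i$ bound $\sum e_j/(12-e_j)$ on each side. ∎

In Case B, we also put $\varepsilon_p=\delta_p(\Delta)$. If $\Delta$ has a zero of multiplicity 12, we pair it with each other zero $x_j$ with weight $e_j/12$. By (6),
$$\psi\ge1-\varepsilon,\qquad\text{so}\qquad\varepsilon\ge1-\lambda,\qquad o(v)\le12+12m(\varepsilon-1).\tag{8}$$

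Define the *budget* $\beta_p=(\delta_p+\varepsilon_p)/2$ when estimating $N_p$ in Case B, and $\beta_p=\delta_p$ otherwise. In Case B, Lemma 3 gives $\ell\le6\gamma$. So in all cases
$$\sum_p\beta_p=2,\qquad\beta\ge1-\lambda+\ell/12,\tag{9}$$
and $\delta,\varepsilon,\beta$ lie in $[0,2]$.

## 5. Counting along the tree

From now on, *weight* means either $w$ or the constant $5/2$.

### 5.1. Edges

On a segment of the axis where $\varphi$ is affine, write $a=\kappa h$, with $\kappa>0$ and $h$ a primitive linear form on $\mathbb Z^2$. Project the segment to the line $h=1$. Its vertices become the rationals of denominator $h\le1/\kappa$ in an interval. We call such rationals *Farey points*. The chains below are familiar from F-theory [AM].

**Lemma 4.** *On the closed segment, the values of $w$ at vertices with $\nu=0$ are bounded by the following table.*

| $\kappa$ | 1/6 | 1/4 | 1/3 | 1/2 | 2/3 | 3/4 | 5/6 | 1 |
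|---|---|---|---|---|---|---|---|---|
| $h=1,2,\dots$ | 9,5,3,2,1,1 | 8,4,2,1 | 7,3,1 | 5,1 | 3 | 2 | 1 | 1 |
| density $d$ for $w$ | 30 | 18 | 12 | 6 | 3 | 2 | 1 | 1 |
| density $d$ for $5/2$ | 30 | 15 | 10 | 5 | 5/2 | 5/2 | 5/2 | 5/2 |

*Here $d$ is the total tabulated weight per unit length. For $\kappa=1/6$ the bounds are equalities. If $n=m\nu>0$ at a vertex, then either $\kappa=1/2$ and the bound increases by $n/h$, or $\kappa=1$ and $w\le n$.*

*Proof.* Only the improvements over Kodaira's table need proof. They follow from Tate's algorithm, by examining the point of the residue curve that corresponds to the segment.

For $\kappa=1/6$, the coefficient $g$ dominates, and its residue has order prime to $h$ at this point. So $IV^*$ and $IV$ are nonsplit, and the cubic of $I_0^*$ is irreducible. For $\kappa=1/4$ and $h=2$, the dominant residue of $f$ has odd order, so the cubic does not split completely. If $\nu>0$, both $f$ and $g$ attain the minimum nearby, so $\kappa\in\frac12\mathbb Z$. For $\kappa=1/2$ and $h=2$, the residue of $g$ has odd order, so $I_n$ is nonsplit. ∎

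Let $F(x)$ be the tabulated weight of $[0,x]$, with endpoints counted half, minus $d\cdot x$. It extends to an odd periodic function.

For $w$, the function $F$ vanishes at every Farey point, because neighbours of denominators $h,h'$ have average weight $d/(hh')$. So $|F|\le9/2$.

For the constant weight, the values of $\frac25F$ at the Farey points in $(0,\frac12]$ are
$$-1,-\tfrac25,0,0,\tfrac15,0\quad(\kappa=\tfrac16),\qquad-\tfrac12,0,0\quad(\kappa=\tfrac14),\qquad-\tfrac13,0\quad(\kappa=\tfrac13),$$
and zero otherwise. So $|F|\le15/4$.

It follows that an interval of length $l$ has tabulated weight at most
$$\begin{cases}dl+9&\text{always},\\ dl+5&\text{if it is open and one endpoint is a Farey point},\\ dl&\text{if it is open and both endpoints have denominator}<1/\kappa.\end{cases}\tag{10}$$

### 5.2. Degeneration

Clear denominators by a unit at $p$, so that $f,g\in\mathbb C[t^{\pm1},s]$. Let $\xi$ be a rational point of the axis with $\nu(\xi)=0$. The *initial pair* $(f_0,g_0)$ at $\xi$ consists of the monomials that attain the minimum in the definition of $\varphi(\xi)$.

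This pair has the same $\varphi(\xi)$, $\sigma(z)$ and $e(z)$ as $(f,g)$. In each direction from $\xi$, once that direction is moved onto the axis, its functions $\varphi,\psi$ are affine along the axis and have slope 1 off it.

**Lemma 5.** *Let $v$ be a vertex on the axis. Let $(U,\Sigma)$ be one of the following:*

1. *the affine toric surface of the cone spanned by $v$ and $(0,1)$, with its fixed point;*
2. *when $v$ is an integer point, the model $\mathbb P^1\times\mathbb A^1$ with central fibre $v$, together with that fibre.*

*Suppose that the initial pair has $a>0$ on all valuations whose centre meets $\Sigma$. Then passing to the initial pair does not decrease the total weight of the vertices centred in $\Sigma$.*

In case 1 these are the vertices in an axis direction at $v$. In case 2 they are all the vertices. In each application below, the hypothesis follows from the description of the initial pair just given.

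*Proof.* The one-parameter subgroup of the torus determined by $\xi$ gives a family $(f_\tau,g_\tau)$ over $\mathbb A^1$. It is trivial over $\tau\ne0$ and has special member $(f_0,g_0)$.

For the weight $w$, let $\mathcal W$ be the Weierstrass model over $U\times\mathbb A^1$ on which $\Omega$ generates the relative canonical sheaf, and put $\mathcal D=0$. It exists because $a(v)\le1$. If $U=\mathbb C^2/\mu_m$, construct it over $\mathbb C^2$ and take the quotient.

For the constant weight, let $\mathcal W=U\times\mathbb A^1$, with the effective boundary $\mathcal D$ given by (5). On a log resolution of $(f_\tau^3,g_\tau^2)$, the moving part has coefficient $1/12$ and the other coefficients are at most $5/6$. So the moving part creates no further divisors of log discrepancy at most 1.

In both cases the special fibre $(W_0,D_0)$ is klt near the preimage of $\Sigma$. By Lemma 1, it suffices to compare the numbers of exceptional divisors over $\Sigma$ with log discrepancy at most 1.

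By inversion of adjunction [KM, 5.50], $(\mathcal W,\mathcal D+W_0)$ is plt near the preimage of $\Sigma\times\mathbb A^1$. Spread out the divisors of the general member to $\mathcal E_1,\dots,\mathcal E_n$. By [BCHM, 1.4.3], there is a projective birational $\mathbb Q$-factorial model $\mathcal Y\to\mathcal W$ that extracts exactly these divisors. Its crepant boundary is effective, and its special fibre $Y_0$ is irreducible and normal [KM, 5.51]. By adjunction, each $\mathcal E_i|_{Y_0}$ is supported on exceptional divisors over $\Sigma$ of log discrepancy at most 1 for $(W_0,D_0)$.

It remains to show that these $n$ restrictions are linearly independent. Suppose $\sum c_i\mathcal E_i|_{Y_0}=0$. The preimage of $\Sigma\times\mathbb A^1$ is projective over $\mathbb A^1$, and nefness passes from one fibre to a very general fibre. Thus $\sum c_i\mathcal E_i|_{Y_\tau}$ is exceptional and numerically trivial over $W_\tau$ for very general $\tau$. The negativity lemma gives $c_i=0$. ∎

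**Lemma 6.** *For the initial pair at $\xi$, let $z$ be a direction with $\sigma=\sigma(z)>0$ and $e=e(z)$.*

1. *If $z$ is fixed, its weight is at most $\max(e,5)/(2\varphi(\xi))+5$. If $a(\xi)\le1/2$, one may replace $\max(e,5)$ by $\max(e,4)$.*
2. *If $z$ is free, its weight is at most $e/(2a(\xi))$.*

*Proof.* Move $z$ onto the axis, and write $\varphi=\varphi(\xi)$. By (4), all its vertices lie on the axis. They fill an open interval of length $l=\kappa^2/(\sigma\varphi)$, whose far endpoint is a Farey point.

For $\kappa\le1/2$, the table gives $d\kappa^2\le6\kappa(1-\kappa)$. If $\sigma<1$, then $\kappa\le\sigma\le1-\kappa$, and so
$$dl\le6(1-\sigma)/\varphi\le e/(2\varphi).$$
If $\sigma=1$, then $dl\le3/(2\varphi)$. For $\kappa>1/2$ we have $\sigma=\kappa$, and $dl\le5/(2\varphi)$.

There is an extra contribution from $\nu$ only if the fibre at $z$ is $I_n$ or $I_n^*$ with $n>0$. It is a left Riemann sum of an increasing linear function.

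- For $\kappa=1/2$ the contribution is at most $ln/(2\sigma)$. The main term becomes $(6+n)/(2\varphi)$ for $I_n^*$, and $(3+n/4)/(2\varphi)$ for $I_n$.
- For $\kappa=1$ the whole $w$-weight is at most $ln/2=n/(2\varphi)$.

Part 1 now follows from (10).

For part 2, the base change makes $\xi$ an integer point with $\varphi=a(\xi)$. There are no vertices unless $a(\xi)+\sigma\le1$. In that case $\kappa\le1/2$, $\sigma<1$, and the last line of (10) applies. ∎

## 6. The local inequality

**Proposition 7.** *Let $N$ denote $N_p$ or $N_p^\circ$. One of the following holds.*

1. *$N\le220\beta$.*
2. *$\beta>3/2$ and $N\le220\beta+19$.*
3. *(Order 42.) The core is a point with $\nu=0$, $m=7$ and $\lambda=1/42$. The reduction has one $II^*$ fibre and seven fibres of type $II$, and $N\le240$.*
4. *(Long.) $S$ has two $II^*$ fibres, the core is fixed pointwise, $\lambda=1/6$, and $\ell\in\{9,\dots,14\}$. Moreover $N_p\le30\ell+52$, respectively $N_p^\circ\le30\ell+60$.*

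*In addition, $N=0$ if $\delta\le1/21$ and, where $\varepsilon$ is used, $\varepsilon\le1/21$.*

Write $W$ for the total weight of $V$, so that $N\le W-1$. There are four cases.

### 6.1. The core is a point $\xi$, and $\nu(\xi)=0$

The reduction is an elliptic K3 surface. Let $m$ be the multiplicity of $\xi$ and $A=m\lambda$.

**Suppose $\lambda>5/6$.** All vertices are integer points with $\varphi=1$. If $m=1$, then $N=0$. Otherwise only the two integer points adjacent to $\xi$ can be vertices. If both are, then $1-\lambda\ge1/12$.

A vertex at distance $r$ has $o\le12(1-\lambda)+(e-12)r$. If $e>12$, then $\sigma\ge1/2$, so $r\le2(1-\lambda)$. Thus $o\le36(1-\lambda)$ in all cases. It follows that $N\le84(1-\lambda)$, and that $N=0$ when $1-\lambda<1/18$.

**Suppose $\lambda\le5/6$.** By Lemma 5(2) we may pass to the initial pair. If $m=1$, Lemma 6 gives $N\le8+12/\lambda\le220(1-\lambda)$, since $\lambda\ge1/6$.

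Let $m\ge2$. Let $e_1,e_2$ belong to the fixed directions, and let $k$ be the sum of $e(z)$ over representatives of the free orbits. Then $e_1+e_2+mk=24$. We have $k\ge1$, since a K3 surface has root rank at most 18. Lemma 6 gives
$$W\le\operatorname{weight}(\xi)+10+\frac{T}{2A},\qquad T=m\max\{2c,\ 24+c-mk\}+k,$$
where $c=4$ if $A\le1/2$, and $c=5$ otherwise. In particular $N\le18+14/\lambda$. This is at most $220(1-\lambda)$ for $1/13\le\lambda\le5/6$.

Now let $\lambda<1/13$. Then $m\ge3$ and $220(1-\lambda)>203$.

- If $A\ge2/3$, then $T\le241$ and $N\le193$.
- If $A=1/2$, then $N\le T+14$. This is at most 202 for $m\le11$, at most 207 for $m=12$, and at most 211 for $m\ge13$. Each bound is below $220(1-1/(2m))$.
- If $A=1/3$, then $\bar f=0$. So $k\ge2$, $T\le100$ and $N\le166$.
- If $A=1/4$, then $\bar g=0$. So $k\ge3$, $T\le68$ and $N\le153$.

Finally let $A=1/6$. Then $\bar f=0$, and $k$ is even and at most 8. Write the fixed slopes as $i/6$ and $j/6$, with $1\le i\le j\le6$, so that $mk=2(i+j)$. The axis gives two intervals with $\kappa=1/6$, of lengths $m/i$ and $m/j$, each starting at an integer. By the values of $F$, its weight is at most
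$$\frac{60(i+j)^2}{kij}+\frac52.$$
The free directions add at most $3k$, and a single vertex when $k=2$. Hence $W\le193$, unless $k=2$ and $(i,j)=(1,5)$ or $(1,6)$. In these two cases the values of $F$ give exact counts:

| $(i,j)$ | $\lambda$ | $\sum w$ | $\#V$ | $N_p$ | $N_p^\circ$ |
|---|---|---|---|---|---|
| $(1,5)$ | 1/36 | 212 | 86 | 211 | 212.5 |
| $(1,6)$ | 1/42 | 241 | 97 | 240 | 240 |

The first row satisfies alternative 1, and the second is alternative 3.

### 6.2. The core is a point $\xi$, and $\nu(\xi)>0$

Four directions have slope $1/2$, and the rest have slope 1. Hence $m\le4$, and $S$ has no exceptional fibre. For the weight $w$ we are therefore in Case B.

Along an axis direction, the tangent line to $\varphi$ at $\xi$ defines a linear minorant $a_0\le a$. It comes from monomials of both $f$ and $g$, so
$$a_0(\mathbb Z^2)\subset\tfrac12\mathbb Z.\tag{11}$$
This holds at any rational axis point with $\nu>0$.

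By (3), at each point other than $\xi$, at most one outward direction has slope $1/2$, and the others have slope at least $2/3$. Choose the axis to follow slope $1/2$ for as long as this is possible within $\{\varphi\le1\}$. By (4) and (11), all vertices in the given direction then lie on the axis and satisfy $a_0\le1$.

If $a_0=h/2$ with $h$ primitive, a vertex with $h=2$ has $a=a_0$. Lemma 4 then gives $w\le1+o/2$. Call such a vertex *light*.

For $\lambda<1/2$, condition (11) leaves four possibilities. Listing the lattice points with $a_0\le1$ gives the following multiplicities of possible vertices.

| $(m,\lambda)$ | fixed slopes | light | other, including $\xi$ |
|---|---|---|---|
| $(2,1/4)$ | 1/2, 1/2 | 3,3,2,1,1 | 2,1,1 |
| $(3,1/6)$ | 1/2, 1 | 5,4,3,3,1 | 3,2,1,1 |
| $(3,1/3)$ | 1/2, 1 | 1 | 3,2,1,1 |
| $(4,1/4)$ | 1, 1 | none | 4,3,2,1,1 |

By (8), and since $\delta\ge2/3$ and $2/3\le\varepsilon\le2$,
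$$N_p\le86+180\max(0,\varepsilon-1)\le110(\tfrac23+\varepsilon)\le220\beta.$$

For $\lambda\ge1/2$, the vertices other than $\xi$ are integer points, with at most one in each direction. The multiplicities of all vertices sum to at most 5, so $N_p\le\#V-1+60\varepsilon$. If $\lambda=1$, then $\#V=1$. Otherwise $\varepsilon\ge1-\lambda\ge1/8$, because $2m\lambda\in\mathbb Z$. In both cases $N_p\le92\varepsilon\le220\beta$.

For the constant weight, $N_p^\circ\le20\le220(1-\lambda)$ if $\lambda<1$, and $N_p^\circ=0$ if $\lambda=1$. The last assertion of the proposition holds because its hypotheses force $\lambda=1$ and, for $w$, $o<1$.

### 6.3. The core is a segment on which $\nu=0$

We begin with two remarks valid for any core of positive length. First, directions leaving its interior have slope 1. Second, the Galois group either fixes the core pointwise or reverses it. If it reverses the core, the midpoint has multiplicity 2, and its two adjacent integer points have $\varphi=\lambda+1/2$. Since some integer point is a vertex, this gives $1/6\le\lambda\le1/2$.

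In the present case, the numbers $e(z)$ in the outward directions at each end sum to 12. At a Galois-fixed end, Lemma 6 bounds their total weight for the initial pair by
$$6/\lambda+5.\tag{12}$$
For $m\ge2$ this uses $\max(12-mk,5)+k/m\le12$.

**The core is reversed.** The midpoint is a vertex. After $t=t'^2$, a half of the core has length $\ell$ and $\kappa=2\lambda\ge1/3$. Apply Lemma 5(1) in each direction at the midpoint. Use the initial pair at the end of the core for the direction along the core, and the one at the midpoint for the others. We get
$$W\le(12\ell+9)+(3/\lambda+5)+(5/\lambda+10),$$
and alternative 1 follows from (9).

**The core is fixed and contains no vertex.** Then $\kappa=\lambda\le5/6$, and the core lies strictly between two consecutive integer points. One of them, say $v$, is a vertex. Degenerating at the end farther from $v$ bounds the weight of the direction containing the core by $d+6/\lambda+5$.

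If $\nu(v)=0$, the remaining weight is at most $9+6/\lambda$, by Lemmas 5 and 6. If $\nu(v)>0$, then $\varphi(v)\ge1/2$, and at most two vertices remain, including $v$. Both have $\psi\ge\lambda$, so $o<12$ and their total weight is at most 22. Thus
$$N\le d+6/\lambda+4+\max(9+6/\lambda,\ 22)\le220(1-\lambda)$$
for each of the seven possible values of $\lambda$.

**The core is fixed and contains a vertex $v$.** If $\lambda=1$, the vertices are the integer points of the core. So $N\le5\ell/2$, and $N=0$ if $\ell<1$. This also proves the last assertion of the proposition in the present case.

Let $\lambda\le5/6$. Apply Lemma 5(1) from $v$ towards each end, with the initial pair at that end. If $v$ is itself an end, apply it to each outward direction. By (10) and (12),
$$N\le d\ell+12/\lambda+18.$$
For $\lambda\ge1/4$ we have $d\le18$, and alternative 1 follows from (9).

For $\lambda=1/6$ we get $N\le30\ell+90$, which gives alternative 1 when $\ell\le8$. Suppose $\ell>8$. Since $\gamma\le7/6$, Lemma 3 shows that there is an exceptional fibre, so $\beta=\delta>3/2$. Unless there are two $II^*$ fibres, Lemma 3 gives
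$$N-220\beta\le96\gamma-280/3<19.$$

If there are two $II^*$ fibres, one lies beyond each end. The other outward directions at that end have $\sum e(z)=2$. So $m\le2$ and $a\le1/3$, which forces $\bar f=0$, a single fibre of type $II$, and $m=1$. Hence $\ell$ is an integer, and $\ell\le14$ by (9). For the initial pair, each end contributes $11+1$ vertices off the core, of total $w$-weight $21+1$. This gives alternative 4.

### 6.4. The core is a segment on which $\nu\not\equiv0$

The function $\nu$ is concave on the core, hence positive in its interior. By (11), $\lambda\in\{1/2,1\}$, and $\lambda=1/2$ if the core is reversed. Let $M$ be an upper bound for $\nu$ on the core.

If $\lambda=1$, the vertices are the integer points of the core, so
$$N_p^\circ\le5\ell/2,\qquad N_p\le\ell+\sum_{r\in\mathbb Z}\nu.\tag{13}$$

Let $\lambda=1/2$. The vertices off the core are integer points. Let $O$ bound $o$ on those that branch from a core point with $\nu>0$. Suppose first that the core is fixed. Then they all lie beyond its ends.

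- Beyond an end with $\nu=0$, we have $\psi>1/2$, so $o\le5$. By (3), the vertices either form a path with increments of $\varphi$ at least $1/6$, or are two points with $\varphi=1$. There are at most three, of total $w$-weight at most 10.
- Beyond an end with $\nu>0$, (11) allows two light vertices if the end is an integer point, and one vertex otherwise. Their total $w$-weight is at most $2+O$.

Let $\Sigma_\nu$ be the sum of $\nu$ over the core points with $2r\in\mathbb Z$, and let $E_1,E_2$ be the weights beyond the ends. Lemma 4 gives
$$N_p\le\Sigma_\nu+6\ell+4+E_1+E_2.\tag{14}$$

If the core is reversed, its vertices have multiplicity 2 and $w\le1+2\nu$. The only other vertices are the two integer points next to the midpoint. Hence
$$N_p\le\Sigma_\nu+M+\ell+2\max(1,O).\tag{15}$$
In both cases $N_p^\circ\le5\ell+15\le220\beta$. It remains to treat $w$.

**Case B.** Put $\theta=\varepsilon-(1-\lambda)$. We have $\ell\le6\gamma$, and by (8) we may take $M=12\theta$ and $O=12\varepsilon$. For $\lambda=1$, (13) gives
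$$N_p\le6\delta+12\varepsilon+72\delta\varepsilon\le84(\delta+\varepsilon).$$

For $\lambda=1/2$, put $u=\gamma+\theta\le3$, so that $220\beta=110(1+u)$. We use $\Sigma_\nu\le(2\ell+1)M$. Then (14) gives
$$N_p\le144\gamma\theta+36u+24\le36u^2+36u+24.$$
This exceeds $110(1+u)$ by at most 16, and does not exceed it when $u\le2$. Since $\theta\le3/2$, (15) gives
$$N_p\le144\gamma\theta+48\theta+6\gamma+12\le36u^2+6u+75\le110(1+u).$$

**Case A.** Consider an end beyond which lies an exceptional fibre of Euler number $e$. Some outward slope there is at most $1/3$, so $\nu=0$ at that end. The reduction is a rational elliptic surface. It has an exceptional fibre of root rank at least $e-2$, and a fibre $I_n$ in the direction of the core, where $n$ is the slope of $\nu$. Its total root rank is at most 8, so $n\le11-e$.

By concavity, the graph of $\nu$ lies under a triangle of base $\ell$ and height $M=\tau\ell$. Lemma 3 gives the following values of $\tau$ and bounds for $C$.

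| largest fibre | exceptional fibres beyond one end | beyond both ends |
|---|---|---|
| $II^*$ | $\tau=1,\ C\le46/5$ | $\tau=3/4,\ C\le12$ |
| $III^*$ | $\tau=2,\ C\le22/3$ | $\tau=6/5,\ C\le26/3$ |
| $IV^*$ | $\tau=3,\ C\le13/2$ | $\tau=3/2,\ C\le7$ |

In every entry,
$$M\ell\le127\gamma^2,\qquad M\le20\gamma,\qquad\max(2M+6\ell,\ 4M+\ell)\le90\gamma.$$
For $\lambda=1$, (13) gives $N_p\le\ell+M\ell/2+M\le172\delta$.

For $\lambda=1/2$ we have $\Sigma_\nu\le M\ell+M$. A vertex counted by $O$ lies at distance $1/(2\sigma)$ from the core, in a direction with $\sigma\in\{1/2,1\}$ and $e(z)\le16$. Convexity of $\psi$ therefore allows $O=M+10$. At least one end has $\nu=0$, so both (14) and (15) give
$$N_p\le127\gamma^2+90\gamma+26.$$
For $\gamma\le3/2$ this exceeds $220\beta=110+220\gamma$ by less than 7, and it does not exceed it when $\gamma\le1$.

Finally, the hypotheses of the last assertion force $\lambda=1$, $\ell<1$ and, for $w$, $M<1$. Hence $N=0$. This proves Proposition 7. ∎

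## 7. Proofs of the theorems

### 7.1. Fibres of order 42 force $\rho(S)\le10$

At such a fibre, a finite base change gives a family of K3 surfaces with Du Val central fibre. Its relative dualizing sheaf is generated by $t^{1-\lambda}ds\wedge dx/y$. By simultaneous resolution, the periods of this form are holomorphic and do not all vanish at the origin.

The form $ds\wedge dx/y$ is single-valued in $t$. So the local monodromy on the transcendental lattice has a primitive 42nd root of unity as an eigenvalue. All twelve primitive roots then occur. Hence $\rho(S)\le10$, and the monodromy invariants in $H^2$ have rank at most 10.

### 7.2. The threefolds $(*)$

The pair $f=t^4P$, $g=t^6Q+t^7+t^5$ defines a Weierstrass model over $\mathbb P^1\times\mathbb P^1$ with trivial canonical class. It has a $II^*$ fibre at $s=\infty$.

At $t=0$ we have $\varphi=\max(r+1/6,-r/6)$ on the axis. This is a fibre of order 42 for which the counts of §6.1 are exact. The same holds at $t=\infty$. Formula (16) below gives $\lambda_p\ge20/21$ elsewhere, so the pair is admissible. The remaining budgets sum to at most $1/21$, so the other fibres contribute nothing. Since $\rho(S)=10$, formula (1) gives
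$$\rho(Y)=11+480=491,\qquad\rho(Z)=2+192=194.$$

### 7.3. Proof of Theorem A

Sum Proposition 7 over $p$, using (2) and (9). At most one fibre has $\beta>3/2$, and at most two have order 42. There are four cases.

1. **No fibre is long or of order 42.** Then $\sum N\le459$, so $R\le480$.
2. **Exactly one fibre has order 42.** Then $\sum N\le240+220\cdot43/42<466$, so $R\le476$.
3. **Two fibres have order 42.** The other fibres have $N=0$. So $\sum N\le480$ and $R\le491$.
4. **Some fibre is long.** Then
$$\sum N_p\le30\ell+52+\tfrac{220}{12}(14-\ell),\qquad\sum N_p^\circ\le30\ell+60+\tfrac{220}{12}(14-\ell)\le480.$$

In all four cases $\sum N_p^\circ\le480$. Hence $\rho(B)\le\rho(Z)\le194$.

It remains to bound $R$ in case 4. Here $\rho(S)\le19$. Indeed, an elliptic K3 surface of Picard number 20 becomes constant after base change, and its core is then a point. So $R\le480$ if $\ell\le13$.

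Suppose $\ell=14$, at $t=0$. Every other fibre has $\delta=0$, so its core is an integer point. The two $II^*$ fibres lie in different directions from that point. Thus no local monodromy exchanges them, and both are defined over $\mathbb C(t)$. We may write
$$y^2=x^3+b_0s^4x+s^5(b_1s^2+b_2s+b_3),\qquad b_i\in\mathbb C(t).$$
The minimum of $\varphi$ is attained on the axis, which gives
$$1-\lambda_p=\min\{\operatorname{val}b_0/4,\ \operatorname{val}b_2/6,\ \operatorname{val}(b_1b_3)/12\}.$$
Since $\lambda_p\le1$ everywhere, $b_0,b_2,b_1b_3$ are polynomials of degrees at most $8,12,24$. At $t=0$, the values $\lambda=1/6$ and $\ell=14$ give $\operatorname{val}b_0\ge4$, $\operatorname{val}b_2=5$ and $\operatorname{val}(b_1b_3)=24$.

Rescale so that $b_1=b_3=t^{12}$, and divide the equation by $s^6t^{12}$. The result is $(*)$, with $(1/t,s)$ in place of $(s,t)$. There is no room for a $III^*$ fibre, so Lemma 2 did not change the birational class of the threefold. By §7.2, $R=\rho(Y)=491$. Sharpness also follows from §7.2. ∎

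### 7.4. Proof of Theorem B

Now $X$ is birational to $Y$. After §7.3, only case 3 remains. In that case no replacement was made, and the two fibres of order 42 satisfy $N_1+N_2\ge470$.

**Step 1: $S$ has a $II^*$ fibre.** Suppose it has none. At each of the two fibres, choose $s$ so that the core is $D(0,1/7)$ and $\varphi=r/6$ just beyond it. Let $r_i\le1$ be maximal such that $\varphi=r/6$ on $[1/7,r_i]$.

Choose $G$ general for these two segments also. Ten zeros of $G$ lie beyond $D(0,r_i)$, and the other zeros have multiplicity at most 2. Let $\Pi_i$ be the sum (7) for the ten zeros. By (6),
$$\Pi_1(r_1-\tfrac17)+\Pi_2(r_2-\tfrac17)\le\tfrac1{21}.$$
All multiplicities are at most 9. So $C\le2+10/3+14/10$ and $\Pi_i>1/25$. Hence some $r_i<1$.

Whenever $r_i<1$, the point $\xi=D(0,r_i)$ has $\nu=0$ and $m\ge2$. Its outward fixed direction has $e=10-mk$, with $k$ as in §6.1.

- If $k=0$, the reduction has at most two singular fibres, so its $j$-invariant is constant. That constant is 0, and $\varphi$ is affine through $\xi$, a contradiction.
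- If $k=1$, then $\bar f\bar g\ne0$. So $mr_i/6\in\frac12\mathbb Z$, and $m\ge4$.

Thus $mk\ge4$, and all zeros of $G$ have multiplicity at most 6. This improves the estimates at both fibres to $C\le2+10/6+14/10$ and $\Pi_i>1/10$. Therefore $r_1+r_2\le16/21$, and both $r_i$ are less than 1.

In the count that gives 240, the vertices beyond $\xi$ have weight at least $30/r_i-9$. Now degenerate this direction at $\xi$ instead of at the core. By Lemmas 5 and 6, that contribution is replaced by at most
$$\frac3{r_i}\Big(\max(10-mk,5)+\frac km\Big)+5\le\frac{45}{2r_i}+5.$$
Since $1/r_1+1/r_2\ge21/4$, we obtain
$$N_1+N_2\le480+28-\tfrac{15}2\cdot\tfrac{21}4<470,$$
a contradiction.

**Step 2: the equation.** The $II^*$ fibre is unique because $\rho(S)\le10$. Put it at $s=\infty$, so that $\deg f\le4$ and $\deg g=7$. The substitution $(s,x,y)\mapsto(\alpha s,\alpha^2x,\alpha^3y)$ and translations of $s$ preserve $\Omega$. Use them to make $g$ monic with no $s^6$ term.

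Give the coefficient of $s^i$ weight $28-6i$ in $f$, and $42-6i$ in $g$. Coming from $s=\infty$, we have $\varphi=1-r/6$ until a second monomial attains the minimum. At that point all slopes are nonnegative. Hence
$$1-\lambda_p=\min_b\frac{\operatorname{val}_pb}{\operatorname{wt}b},\tag{16}$$
where $b$ runs over the nonleading coefficients. It follows that a coefficient of weight $k$ is a section of $\mathcal O_{\mathbb P^1}(2k)$.

Put the two special fibres at $0$ and $\infty$. A coefficient of weight $k$ vanishes at both to order at least $41k/42$. For $k<42$ it is therefore a constant times $t^k$. The coefficient of weight 42 is $t^{41}(c_0+c_1t+c_2t^2)$, with $c_0c_2\ne0$. Rescaling $(s,x,y)$ by $(t^6,t^{14},t^{21})$, and then rescaling the variables by constants, gives $(*)$. ∎

### 7.5. Proof of Theorem C

For smooth $X$ we have $h^{1,1}=\rho(X)$ and $\chi=2(h^{1,1}-h^{2,1})$.

**The bound $\chi\le960$.** By Theorem B, we may assume that $X$ is birational to $(*)$. Minimal models of threefolds are connected by flops, which preserve smoothness and Betti numbers [K1]. So we may take $X=Y$, fibred over the $t$-line.

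The fibre $Y_0$ has 241 components. The exact sequence of a tubular neighbourhood and §7.1 give $b_2(Y_0)\le240+10$. Hence $\chi(Y_0)\le1+250+241=492$, and likewise for $Y_\infty$.

Let $H\subset\mathbb C^3\times\mathbb C^*$ be the affine hypersurface $(*)$. It is factorial, because its fibres over $\mathbb C^*$ are irreducible and $\operatorname{NS}(S)$ is generated by the zero section and the components of the $II^*$ fibre. It has no exceptional crepant divisors, by §7.2. So $H$ is an open subset of $Y$. Its complement over $\mathbb C^*$ is the same configuration of curves in every fibre, and has Euler characteristic 0.

Put $\Phi=y^2-x^3-Px-Q$. Then $H$ is the double cover of $\mathbb C^3$ branched along $\Phi=\pm2$, and these two levels are smooth because $H$ is. The polynomial $\Phi$ is $y^2-x^3-cs^7$ plus terms of lower weight. So its smooth levels are bouquets of twelve 2-spheres [Br]. Thus $\chi(H)=2-26=-24$, and
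$$\chi(X)\le2\cdot492-24=960.$$

**The bounds $h^{2,1}\le491$ and $\chi\ge-960$.** We follow Taylor's parameter count. The deformation space of $X$ is smooth of dimension $h^{2,1}$, and its period map is an immersion. Since $H^2(\mathcal O_X)=0$, the fibration deforms with $X$ [K2].

Each small deformation rationally dominates its Jacobian, so its periods are rational linear combinations of the periods of the Jacobian. There are only countably many such combinations. Hence $h^{2,1}$ is at most the largest number of Weierstrass moduli among the minimal bases that occur. These bases are Enriques surfaces, $\mathbb P^2$, or $\mathbb F_n$. Here $n\le12$, because $a>0$ on the negative section.

The stabilizer of an admissible pair in $\operatorname{Aut}(\text{base})\times\mathbb C^*$ is finite for a rational base, since otherwise the threefold would be uniruled. The count is at most 11 for Enriques surfaces, 272 for $\mathbb P^2$, and 243 for $\mathbb F_0$. For $n\ge1$ it is
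$$130+30n+\sum_{i=1}^4(9-in)_++\sum_{i=1}^6(13-in)_+.$$
This is convex in $n$, and equals $243,462,491$ at $n=1,11,12$. So $h^{2,1}\le491$.

If $h^{2,1}\le462$, then $\chi>-960$. Otherwise some deformation has its Jacobian over $\mathbb F_{12}$, with a $II^*$ fibre along the negative section. A rational section persists under deformation, because line bundles deform. Formula (1) is then an equality, and it gives $h^{1,1}\ge2+1+8=11$. Hence $\chi\ge2(11-491)=-960$. ∎

## References

- [AM] P. Aspinwall, D. Morrison, *Point-like instantons on K3 orbifolds*, Nucl. Phys. B 503 (1997).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BL] C. Birkar, S.-J. Lee, *A Picard rank bound for base surfaces of elliptic Calabi–Yau 3-folds*, arXiv:2507.06317.
- [Br] S. A. Broughton, *Milnor numbers and the topology of polynomial hypersurfaces*, Invent. Math. 92 (1988).
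- [CCS] P. Candelas, A. Constantin, H. Skarke, *An abundance of K3 fibrations from polyhedra with interchangeable parts*, Comm. Math. Phys. 324 (2013).
- [CPR] P. Candelas, E. Perevalov, G. Rajesh, *Toric geometry and enhanced gauge symmetry of F-theory/heterotic vacua*, Nucl. Phys. B 507 (1997).
- [Du] J. Durbin, *Design of multi-stage surveys for the estimation of sampling errors*, Appl. Statist. 16 (1967).
- [FHS] S. Filipazzi, C. Hacon, R. Svaldi, *Boundedness of elliptic Calabi–Yau threefolds*, J. Eur. Math. Soc. 27 (2025).
- [GMPSW] A. Grassi, R. Miranda, K. Paranjape, V. Srinivas, T. Weigand, *Bounds on the Mordell–Weil rank of elliptic fibrations*, arXiv:2603.24666.
- [Gra] A. Grassi, *On minimal models of elliptic threefolds*, Math. Ann. 290 (1991).
- [Gro] M. Gross, *A finiteness theorem for elliptic Calabi–Yau threefolds*, Duke Math. J. 74 (1994).
- [GW] A. Grassi, D. Wen, *Higher dimensional elliptic fibrations and Zariski decompositions*, arXiv:1904.02779.
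- [K1] J. Kollár, *Flops*, Nagoya Math. J. 113 (1989).
- [K2] J. Kollár, *Deformations of elliptic Calabi–Yau manifolds*, in Recent Advances in Algebraic Geometry, Cambridge, 2015.
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [KVX] H.-C. Kim, C. Vafa, K. Xu, *Finite landscape of 6d N=(1,0) supergravity*, arXiv:2411.19155.
- [Lee] S.-J. Lee, *Explicit bounds in elliptic Calabi–Yau threefolds: dialogues between physics and geometry*, arXiv:2611.37923.
- [LLR] Q. Liu, D. Lorenzini, M. Raynaud, *Néron models, Lie algebras, and reduction of curves of genus one*, Invent. Math. 157 (2004).
- [MT] D. Morrison, W. Taylor, *Toric bases for 6D F-theory models*, Fortsch. Phys. 60 (2012).
- [Ta] W. Taylor, *On the Hodge structure of elliptically fibered Calabi–Yau threefolds*, arXiv:1205.0952.
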